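\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title[Chaos for the NLS on the interval]{\sc Chaos and Growth of Sobolev Norms for the NLS Equation on the Interval with $t$-Periodic Dirichlet Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
The unified method solves the Dirichlet problem for the cubic nonlinear Schr\"odinger equation on a finite interval once the Neumann values are known. Lenells and Fokas characterized these values by nonlinear integral equations, which leaves open whether they behave like quantities of an integrable system. Here we show that in general they do not, in both the focusing and the defocusing case. We construct an arbitrarily small, smooth, periodic function $g(t)$ with the following property: for zero initial data and Dirichlet datum $Ag(t)$, the Neumann value, sampled once per period, reproduces any given infinite sequence of coin tosses for a suitable amplitude $A$. For each amplitude in an interval, the period map has a compact invariant set of smooth functions with positive topological entropy. It follows that the problem has no action-angle variables, and that the order of perturbation theory needed to compute the Neumann value grows exponentially in time. We also construct small periodic data, of arbitrarily high finite smoothness, for which the solution stays small while one of its Sobolev norms grows almost linearly.
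\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
This paper concerns the long-time behavior of the Dirichlet to Neumann map for the nonlinear Schr\"odinger (NLS) equation on an interval:
\begin{equation}\label{nls}
\begin{gathered}
iq_t+q_{xx}-2\lambda|q|^2q=0,\qquad \lambda=\pm1,\quad 0<x<L,\\
q(x,0)=q_0(x),\qquad q(0,t)=g_0(t),\qquad q(L,t)=0 .
\end{gathered}
\end{equation}
The unified method of Fokas \cite{F} was implemented for this problem in \cite{FI}. It leads to a Riemann-Hilbert problem whose data involve the unknown Neumann values, in particular $g_1(t)=q_x(0,t)$. For $q_0=0$, Lenells and Fokas \cite{LF3} expressed these values through a system of nonlinear integral equations, and showed that the system can be solved to every order in the size of the data.

Boundary conditions of this kind are called {\it non-linearizable}. The term records that no linearization is known, and one would like to know whether integrability is really lost. The standard test is provided by $t$-periodic data. On the half-line, perturbative computations suggest that the Neumann value becomes periodic \cite{LF2,LFper}. The linear problem on the interval was studied in \cite{D}. On the other hand, fractal behavior was observed numerically in \cite{ADP} for the sine-Gordon equation with a Robin condition, and the recent survey \cite{AK} asks which boundary conditions make an equation with a Lax pair non-integrable.

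We prove that arbitrarily small periodic Dirichlet data can do so. Our results hold for both signs of $\lambda$ and every $L$.
\begin{itemize}
\item There is a smooth $\tau$-periodic function $g$ such that, for $q_0=0$ and $g_0=Ag$, the numbers $|g_1(n\tau)|$, $n\geq2$, follow any prescribed infinite sequence of `high' and `low' values for a suitable amplitude $A$. For fixed $A$, the period map has a compact invariant set which factors onto the full shift (theorem \ref{chaosth}).
\item The perturbative scheme of \cite{LF3} must be carried to order at least $2^{n-3}$ in order to resolve $g_1(n\tau)$, and there are no action-angle variables (corollaries \ref{pertcor} and \ref{aacor}).
\item For every $\delta>0$ there are small periodic data of class $C^r$, with $r$ as large as we please, such that the solution with $q_0=0$ stays small for all time and satisfies $\|q(\cdot,n\tau)\|_{H^{2r-2}}\geq n^{1-\delta}$ for all large $n$ (theorem \ref{growthth}).
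\end{itemize}

Horseshoes for dispersive equations have mostly been obtained in the presence of damping, see \cite{HM,Li} and the discussion in \cite{GGMP}. Without damping there are infinitely many neutral modes, and a chaotic motion keeps forcing all of them. For this reason the symbolic dynamics found in \cite{GGMP} for several Hamiltonian PDEs is valid only for a finite time. Similarly, the growth of Sobolev norms, a problem emphasized in \cite{Bou}, was obtained by a large finite factor on the two-dimensional torus in \cite{CKSTT}, while the unbounded solutions of \cite{HPTV} use a non-compact direction. Problem (\ref{nls}) is undamped and posed on a compact domain, and our results hold for all time.

The idea is to let the chaotic motion of the lowest mode steer all the other modes. The proof has three ingredients.
$(a)$ Averaging reduces the lowest mode to a kicked twist map of Ikeda type \cite{I}. The resonant system is that of Kuksin and P\"oschel \cite{KP}, with an additional term produced by the boundary data.
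$(b)$ A large $j$ analysis shows that in one period the $j$th mode is rotated and then translated, and that the direction of the translation is the same for all $j$. Here we combine adiabatic expansions (cf.\ \cite{Ne}) with a paralinearization in time (cf.\ \cite{Bony}).
$(c)$ The twist map has more branches than are needed to code a binary sequence, and we use the spare ones to select this direction. The selection rule is a sigma-delta scheme (cf.\ \cite{DD}), which imitates a control constructed in the spirit of the moment method \cite{FR}. In finite dimensions, the steering of neutral variables by a choice of symbols is familiar from \cite{BD,BBD,GT}.

The paper is arranged as follows. Section \ref{prelsec} introduces the boundary data and describes the period map. In section \ref{steersec} we construct orbits for which both the symbols and the slow evolution of all higher modes are prescribed. Sections \ref{dnsec} and \ref{growthsec} contain the main theorems. Ingredients $(a)$ and $(b)$ are established in appendices \ref{avapp} and \ref{highapp}.

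We stress that our data are specially constructed, have a long period, and are not analytic. We make no claim about typical amplitudes, about single exponentials, or about norm growth for $C^\infty$ data.

\section{Preliminaries}\label{prelsec}
By scaling we may take $L=\pi$. Writing $q=\sqrt\eps\,u$ and $g_0=\sqrt\eps\,G$, we obtain
\begin{equation}\label{ueq}
iu_t+u_{xx}=\eps\cN(u),\quad \cN(u)=2\lambda|u|^2u,\qquad u(0,t)=G(t),\quad u(\pi,t)=0 .
\end{equation}
Let $e_j=\sqrt{2/\pi}\sin jx$, $u_j=\int_0^\pi ue_j\,dx$, and $u_\perp=u-u_1e_1$. We denote by $X^s$ the space with norm $\|u\|_s^2=\sum j^{2s}|u_j|^2$, and by $\|\cdot\|$ the $L^2$ norm. Thus $X^s$ consists of the odd $2\pi$-periodic functions of class $H^s$. We also set
$$b(x)=\sinh\frac{\pi-x}{2},\qquad \nu_j=-\frac{\lambda}{j^2+1/4}.$$

\subsection{The boundary data}
The parameters are chosen in the following order.
\begin{itemize}
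\item Fix $\psi\in C_c^\infty(\frac12,\frac34)$ with $\psi\geq0$ and $\int\psi=1$. Set
$$c_*=\frac{1}{100(\sup|\psi|+\sup|\psi'|)},\quad \mu=\frac{c_*}{1000},\quad \theta_*=\frac{8\lambda\mu\|b\|^2}{\sinh\pi},\quad \phi_*=\theta_*+\mu\nu_1 .$$
Constants depending only on $\psi$ are called absolute.
\item $\eta>0$ is a small absolute constant, and $K_0\geq\eta^{-2}$ satisfies
\begin{equation}\label{K0}
e^{-i(\lambda K_0+\phi_*)}=e^{2\pi i/3}.
\end{equation}
The real function $a\in C_c^\infty(0,1)$ satisfies $\int a^2=6\mu/(K_0\sinh\pi)$.
\item $N\geq3$ is an odd integer, and $M$ is an integer which is large in terms of $N$.
\item Next come a large number $T$, then integers $1=J_M<J_{M+1}<\cdots$, and finally a large period $\tau\in8\pi\N$.
\end{itemize}
The letter $C$ denotes constants independent of $T$, the $J_m$, $\tau$, and $j$. Further dependence is shown by subscripts.

Let $\beta_1=1$. For $j\geq2$ we use one of two definitions:
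\begin{align*}
&\text{smooth case:}&&\beta_j=T^{-5}j^{-2m-N}\quad\text{for } J_m<j\leq J_{m+1},\ m\geq M;\\
&\text{finite case:}&&\beta_j=T^{-5}j^{-2M-N}.
\end{align*}
In both cases $\sum_k k^{2M+1}\beta_k\leq2$. Fix $\chi\in C_c^\infty(-12,-4)$ such that $\int\chi(t)e^{int}dt=\delta_{n0}$ for $n\in\Z$. It can be obtained by mollifying the normalized indicator function of an interval of length $2\pi$. We let $G$ be the $\tau$-periodic function given on $[0,\tau]$ by
\begin{equation}\label{Gdef}
G(t)=a(t/\tau)\,b(0)\,e^{it/4}+\Gamma(t-\tau),\qquad
\Gamma(t)=-i\sqrt{\frac\pi2}\,\chi(t)\sum_{k\geq1}\frac{\beta_k}{k}e^{-ik^2t}.
\end{equation}
The first term will separate the frequencies of the modes, and the second gives each mode one kick per period. The function $G$ vanishes within distance $4$ of $\tau\Z$. It is $C^\infty$ in the smooth case and $C^{M+(N-1)/2}$ in the finite case, with bounds independent of $\tau$. Finally, we put
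$$\eps=\frac{\pi K}{3\tau},\qquad |K-K_0|\leq2\eta .$$
Varying $K$ changes only the amplitude of $g_0$.

\subsection{The period map}
Let $F$ be the map $u(\cdot,0)\mapsto u(\cdot,\tau)$ of (\ref{ueq}). We regard $K$ as an additional coordinate which is fixed by $F$, and usually omit it from the notation. Distances are measured in $L^2\times\R$. Let
$$\cB=\{(u,K):\|u\|_{2M}\leq2,\ |K-K_0|\leq2\eta\}.$$
We define the averaged map $F^0$ by
\begin{equation}\label{F0}
\begin{gathered}
F^0(u)_j=e^{-i(\Theta^0+\vartheta^0\nu_j-\lambda K|u_j|^2/3)}u_j+\beta_j,\qquad j\geq1,\\
\Theta^0=\frac{4\lambda K}{3}\|u\|^2+\theta_*\frac K{K_0},\qquad \vartheta^0=\mu\frac K{K_0}.
\end{gathered}
\end{equation}

\begin{lemma}\label{avlemma}
For large $\tau$ and initial data in $\cB$, the solution of (\ref{ueq}) exists on $[-3,\tau+3]$. The map $F$ is injective and Lipschitz on $\cB$, and the following hold.
\begin{itemize}
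\item[$(a)$] If $m\geq M$ and
\begin{equation}\label{level}
\|u(\cdot,0)\|_{2m}\leq B,\qquad \sum_k k^{2m+1}\beta_k\leq B,
\end{equation}
then $\|\partial_t^lu(\cdot,t)\|_{H^{2m-2l}}\leq C_{m,B}$ for $0\leq l\leq m$, and $u(\cdot,\tau)\in X^{2m}$.
\item[$(b)$] $\|F-F^0\|\leq C\eps$. Along any curve in $\cB$ which is $C^1$ in $L^2\times\R$, the map $F$ is $C^1$ and $\|(F-F^0)'\|\leq C\eps^{1/2}(\|u'\|+|K'|)$.
\end{itemize}
\end{lemma}
\begin{proof}
See appendix \ref{avapp}.
\end{proof}

By $(a)$ with $m=M$, there is a set $\cB_*\supset\cB\cup F(\cB)$, defined like $\cB$ but with a larger fixed radius.

\subsection{Asymptotics}
The error in lemma \ref{avlemma}$(b)$ is much larger than $\beta_j$ when $j$ is large. The next lemma replaces $u_j$ by a corrected coordinate whose evolution is known far more precisely.

\begin{lemma}\label{highlemma}
For large $M$ and $\tau$ there are real functions $\Theta,\vartheta$ and a complex function $P$ on $\cB$, and complex functions $\zeta_j$, $j\geq2$, on $\cB_*$ with $\zeta_j(0)=0$, such that:
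\begin{itemize}
\item[$(a)$] $|\Theta-\Theta^0|+|\vartheta-\vartheta^0|+|P-1|\leq C\eps^{1/2}$. The functions $\Theta,\vartheta,P,\zeta_j$ are H\"older continuous with exponent $\frac12$ and constant $C$.
\item[$(b)$] If $s\geq2M$ is real and $\|u\|_s\leq B$, then
\begin{equation}\label{smoothing}
\sum_{j\geq2}j^{2s+1/2}|\zeta_j(u)-u_j|^2\leq C_{s,B}\,\eps^2 .
\end{equation}
Moreover, for integers $M\leq m\leq M+N$,
\begin{equation}\label{tame}
|\zeta_j(u)|\leq Cj^{1/8-2m}\|u\|_{2m}.
\end{equation}
\item[$(c)$] If $u\in\cB$ satisfies (\ref{level}), there are real numbers $\delta_j$ with $|\delta_j|\leq Cj^{-4}$ and
$$\bigl|\zeta_j(Fu)-e^{-i(\Theta+\vartheta\nu_j+\delta_j)}\zeta_j(u)-\beta_jP\bigr|\leq C\eps j^{-2}\beta_j+C_{m,B}\,j^{-2m-N-5}.$$
\end{itemize}
\end{lemma}
\begin{proof}
See appendix \ref{highapp}.
\end{proof}

Our orbits will stay in the compact set
$$\cG=\bigl\{(u,K)\in\cB_*:\ |u_1|\leq\tfrac32,\ \ |\zeta_j(u)|\leq T^2j^{N-1}\beta_j\ \text{ for all } j\geq2\bigr\}.$$

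\begin{lemma}\label{lawlemma}
For every large $T$ the $J_m$ can be chosen so that the following holds for all large $\tau$. On $\cG$ we have $\|u_\perp\|_{2M}\leq T^{-2}$, so that $\cG\subset\cB$, and
\begin{equation}\label{law}
\bigl|\zeta_j(Fu)-e^{-i(\Theta+\vartheta\nu_j+\delta_j)}\zeta_j(u)-\beta_jP\bigr|\leq T^{-2}j^{-2}\beta_j,\qquad j\geq2,
\end{equation}
for some real $\delta_j$ with $|\delta_j|\leq T^{-2}j^{-7/2}$. Furthermore, $|\zeta_j(ze_1)|\leq\beta_j$ for $|z|\leq2$. In the smooth case, $\cG$ is bounded in every $X^s$.
\end{lemma}
\begin{proof}
On $\cG$ we have $|\zeta_j|\leq T^{-3}j^{-2M-1}$, so (\ref{smoothing}) gives $\|u_\perp\|_{2M}\leq T^{-3}+C\eps$.

Consider the smooth case, and suppose that $J_M,\dots,J_m$ have been chosen. Whatever the later choices, the sums $\sum k^{2m+1}\beta_k$ and $\sum j^{4m}|\zeta_j|^2$ are bounded on $\cG$ in terms of $m$ and $J_m$. Applying (\ref{smoothing}) with $s=2M,2M+\frac14,\dots$ in turn, we find that (\ref{level}) holds on $\cG$ with $B=B(m,J_m)$. For $J_{m+1}<j\leq J_{m+2}$ we have $j^{-2}\beta_j=T^{-5}j^{-2m-N-4}$. Hence lemma \ref{highlemma}$(c)$ gives (\ref{law}) for these $j$, provided that $J_{m+1}$ is large and $2C\eps\leq T^{-2}$. By (\ref{smoothing}), $|\zeta_j(ze_1)|\leq C_s\eps j^{-s}$ for all $s$, so a large $J_{m+1}$ also ensures $|\zeta_j(ze_1)|\leq\beta_j$ for these $j$. In the finite case, the same argument with $m=M$ covers all $j>J_{M+1}$.

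For the finitely many $j\leq J_{M+1}$ we take $\delta_j=-\lambda K|u_j|^2/3$, so that $|\delta_j|\leq CT^{-4}j^{-4M}$. By lemmas \ref{avlemma}$(b)$ and \ref{highlemma}$(a),(b)$, both the left-hand side of (\ref{law}) and $|\zeta_j(ze_1)|$ are at most $C\eps^{1/2}$. It remains to take $\tau$ large.
\end{proof}

\section{Solutions with prescribed behavior}\label{steersec}
The following notation is used in this section and the next two.
\begin{itemize}
\item Constants implied by $O(\cdot)$ are absolute. The symbol $o(1)$ denotes a quantity bounded by $C(T^{-2}+\eps^{1/4})$, which we may assume smaller than $\eta^2$.
\item $\cI_0=[1-\eta,1-\frac\eta2]$ and $\cI_1=[1+\frac\eta2,1+\eta]$.
\item A $C^1$ curve $I\mapsto(u,K)\in L^2\times\R$, $|I-1|\leq\eta$, is {\it admissible} if
$$|u_1|^2=I,\qquad |u_1-e^{i\pi/3}|\leq3\eta,\qquad \|u'\|\leq1,\qquad |K'|\leq1 .$$
\item $T_j=Tj^{7/2}$ and $R_j=c_*j^{-2}T_j$.
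\item A {\it profile} is a family of numbers $\varrho_{j,m}$, $j\geq2$, $m\geq0$, with
$$\varrho_{j,0}=0,\qquad 0\leq\varrho_{j,m}\leq j^{N-5/2}R_j,\qquad |\varrho_{j,m+1}-\varrho_{j,m}|\leq R_j/2 .$$
\item For an orbit $u^n=F^n(u)$ we set
\begin{gather*}
\Psi_n=\sum_{l<n}\Theta(u^l),\qquad \sigma_n=\sum_{l<n}\vartheta(u^l),\qquad P_n=e^{i\Psi_{n+1}}P(u^n),\\
y_j(n)=\frac{\mu}{\beta_j}\,e^{i(\Psi_n+\nu_j\sigma_n)}\zeta_j(u^n).
\end{gather*}
\end{itemize}
Since $\mu/2\leq\vartheta\leq2\mu$, we may use $\sigma_n$ as a time variable. For $u^n\in\cG$, equation (\ref{law}) gives
\begin{equation}\label{yeq}
\bigl|y_j(n+1)-e^{-i\delta_j(u^n)}y_j(n)-\mu e^{i\nu_j\sigma_{n+1}}P_n\bigr|\leq T^{-2}j^{-2}.
\end{equation}
Thus all the modes are driven by the single sequence $P_n$.

\begin{theorem}\label{steerth}
Let $T$ and $\tau$ be large. Let $\gamma$ be an admissible curve in $\cG$ on which $|\zeta_j|\leq3\beta_j$ for all $j\geq2$. Let $\omega_0,\omega_1,\ldots\in\{0,1\}$, and let $\varrho$ be a profile. Then there are nonempty closed intervals $\Xi_0\supset\Xi_1\supset\cdots$, with $\Xi_n$ independent of $\omega_n,\omega_{n+1},\dots$, such that for $\xi\in\Xi_n$ the orbit of $\gamma(\xi)$ satisfies
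\begin{align}
&u^l\in\cG\quad(l\leq n),\qquad |u^l_1|^2\in\cI_{\omega_l}\quad(l<n),\label{itin}\\
&\bigl||y_j(l)|-\varrho_{j,m}\bigr|\leq2R_j\quad\text{if } l\leq n \text{ and } mT_j\leq\sigma_l<(m+1)T_j.\label{track}
\end{align}
In particular, for $\xi\in\bigcap_n\Xi_n$ these statements hold for all $l$.
\end{theorem}

The proof uses three lemmas. The first shows that each symbol can be realized with three different values of the phase $\Theta$.

\begin{lemma}\label{stretchlemma}
Given an admissible curve in $\cG$, each of $\cI_0$ and $\cI_1$ contains three closed intervals with the following properties. On each interval, $I\mapsto\tilde I=|F(u)_1|^2$ is a diffeomorphism onto $[1-\eta,1+\eta]$ with $|d\tilde I/dI|\geq K_0$, and the image curve, parametrized by $\tilde I$, is admissible. On the $k$th interval, $k=0,1,2$, we have $e^{i\Theta}=we^{2\pi ik/3}+O(\eta)$, where $w$ is a constant of modulus one.
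\end{lemma}
\begin{proof}
Let $\alpha=\arg u_1-\lambda KI-\phi_*K/K_0$, so that $\alpha'=-\lambda K_0+O(1)$. By (\ref{F0}), lemma \ref{avlemma}$(b)$, and the bound $\|u_\perp\|\leq T^{-2}$,
\begin{equation}\label{twist}
F(u)_1=\sqrt I e^{i\alpha}+1+o(1),\qquad \frac{dF(u)}{dI}=-i\lambda K_0\sqrt Ie^{i\alpha}e_1+O(1).
\end{equation}
On each $\cI_i$ the function $\alpha$ is monotone and varies by at least $K_0\eta/4$, which is large. Hence it crosses the windows $|\alpha-\frac{2\pi}3-2\pi m|\leq2\eta$ for three consecutive integers $m$.

On such a window, (\ref{twist}) gives $|F(u)_1-e^{i\pi/3}|\leq\frac52\eta+O(\eta^2)$ and
$$\frac{d\tilde I}{dI}=\sqrt3\,\lambda K_0(1+O(\eta)),\qquad \Bigl\|\frac{dF(u)}{dI}\Bigr\|=K_0(1+O(\eta)).$$
At the two ends of the window, $\tilde I=1+\frac12(I-1)\pm2\sqrt3\,\eta+O(\eta^2)$. These values lie on opposite sides of $[1-\eta,1+\eta]$. Restricting to the preimage of this interval, we obtain an admissible curve.

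Finally, $\lambda KI=-\frac\pi3-\phi_*-2\pi m+O(\eta)$ on the window. Therefore
$$\Theta=\tfrac43\lambda KI+\theta_*+O(\eta)=\text{const}-\tfrac{8\pi}{3}m+O(\eta),$$
and three consecutive values of $m$ give the three phases.
\end{proof}

The second lemma provides a bounded signal which addresses each mode separately. Given complex numbers $c_{j,m}$ with $|c_{j,m}|\leq R_j$, we define
\begin{gather*}
H_j(\sigma)=\sum_{m\geq0}\frac{c_{j,m}}{T_j}\psi\Bigl(\frac\sigma{T_j}-m\Bigr),\qquad D=\sum_{j\geq2}D_j,\\
D_j=\frac{i}{\nu_j}\frac{d}{d\sigma}\bigl(H_je^{-i\nu_j\sigma}\bigr)=\Bigl(H_j+\frac{iH_j'}{\nu_j}\Bigr)e^{-i\nu_j\sigma}.
\end{gather*}

\begin{lemma}\label{signallemma}
We have $|D|\leq\frac1{100}$. On any interval of length at most $2T_j$,
$$\int De^{i\nu_j\sigma}d\sigma=\int H_j\,d\sigma+O(R_j/T).$$
\end{lemma}
\begin{proof}
We have $|H_k^{(l)}|\leq c_*k^{-2}T_k^{-l}\sup|\psi^{(l)}|$ and $T_k|\nu_k|\geq1$. This gives the bound on $D$, and shows that $D_j$ contributes $\int H_j+O(1)$.

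Let $k\neq j$, $\Delta=\nu_j-\nu_k$, $k_+=\max(j,k)$, and $k_-=\min(j,k)$. Then
\begin{equation}\label{gap}
|\Delta|\geq\frac{|j-k|}{2k_+k_-^2},\qquad T_k|\Delta|\geq\frac T4\min(k,|j-k|).
\end{equation}
If $k>j$, we integrate by parts twice in $\int(H_k+iH_k'/\nu_k)e^{i\Delta\sigma}d\sigma$. If $k<j$, we first use that $D_k$ is a derivative:
$$\int D_ke^{i\nu_j\sigma}d\sigma=O(1)+\frac{\nu_j}{\nu_k}\int H_ke^{i\Delta\sigma}d\sigma,$$
and then integrate by parts twice. In both cases the contribution of $D_k$ is
$$O\Bigl(\mathbf 1_{k<j}+\frac1{k_+^2|\Delta|}+\frac{T_j}{j^2(T_k\Delta)^2}\Bigr).$$
By (\ref{gap}), the sum over $k$ is $O(j\log j+j^{-2}T_jT^{-2})=O(j^{3/2})=O(R_j/T)$.
\end{proof}

The third lemma shows that $P_n$ has the same effect as $D$ as long as the discrepancy
$$S_n=\sum_{l<n}P_l-\frac1\mu\int_0^{\sigma_n}D\,d\sigma$$
remains bounded.

\begin{lemma}\label{windowlemma}
Let $n_1<n_2$ and $\sigma_{n_2}-\sigma_{n_1}\leq2T_j$. Suppose that $u^n\in\cG$ for $n<n_2$ and $|S_n|\leq12$ for $n\leq n_2$. Then
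$$\biggl||y_j(n_2)|-\Bigl|y_j(n_1)+\int_{\sigma_{n_1}}^{\sigma_{n_2}}H_j\,d\sigma\Bigr|\biggr|\leq\frac{R_j}{10}.$$
\end{lemma}
\begin{proof}
For $n_1\leq n\leq n_2$ let $Z_n=\mu\sum_{n_1\leq l<n}e^{i\nu_j\sigma_{l+1}}P_l$. We insert
$P_l=S_{l+1}-S_l+\mu^{-1}\int_{\sigma_l}^{\sigma_{l+1}}D$ and sum by parts. This gives
$$\Bigl|Z_n-\int_{\sigma_{n_1}}^{\sigma_n}De^{i\nu_j\sigma}d\sigma\Bigr|\leq24\mu+26\mu|\nu_j|T_j\leq50\mu j^{-2}T_j=\frac{R_j}{20}.$$
By lemma \ref{signallemma}, $Z_n$ is within $R_j/20+O(R_j/T)$ of $\int_{\sigma_{n_1}}^{\sigma_n}H_j$. In particular, $Z_n=O(R_j)$.

There are at most $4T_j/\mu$ steps, so $E_n=\sum_{n_1\leq l<n}\delta_j(u^l)$ has total variation $O(1/T)$. Iterating (\ref{yeq}), we find
$$e^{iE_{n_2}}y_j(n_2)=y_j(n_1)+\sum_{n_1\leq l<n_2}e^{iE_{l+1}}(Z_{l+1}-Z_l)+O(R_j/T^2).$$
Another summation by parts shows that the sum equals $Z_{n_2}+O(R_j/T)$.
\end{proof}

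\begin{proof}[Proof of theorem \ref{steerth}]
We construct the intervals $\Xi_n$ and the numbers $c_{j,m}$ together, starting from $\Xi_0=[1-\eta,1+\eta]$. The $c_{j,m}$ do not depend on $\xi$, and those not yet assigned are treated as zero. The induction hypothesis consists of (\ref{itin}), (\ref{track}), and the following statements for $l\leq n$:
\begin{itemize}
\item[(i)] The curve $F^l\gamma(\Xi_l)$ is admissible and, for $l\geq1$, is obtained from the previous one by lemma \ref{stretchlemma}.
\item[(ii)] $|S_l|\leq12$ on $\Xi_n$.
\item[(iii)] $\bigl||y_j(l)|-\varrho_{j,m}\bigr|\leq R_j/4$ on $\Xi_n$ whenever $(m-\frac14)T_j\leq\sigma_l\leq(m+\frac12)T_j$.
\end{itemize}
All of this holds for $n=0$, since $|y_j(0)|\leq3\mu$. Suppose that it holds for $n$, and let $\xi_n$ be the midpoint of $\Xi_n$.

\smallskip\noindent{\it Step 1: oscillations on $\Xi_n$.}
By (i), the point $(u^l,K)$ varies by at most $4\eta K_0^{l-n}$ on $\Xi_n$. The functions $\Theta^0$ and $\vartheta^0$ have Lipschitz constants $O(K_0)$. By lemma \ref{highlemma}$(a)$, the functions $\Theta-\Theta^0$, $\vartheta-\vartheta^0$, and $P$ are H\"older continuous with exponent $\frac14$ and constant $o(1)$. Hence $\Theta(u^l)$, $\vartheta(u^l)$, and $P(u^l)$ vary by $O(\eta2^{(l-n)/4})$ for $l<n$. Summing, we obtain
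\begin{equation}\label{osc}
\operatorname{osc}\Psi_l+\operatorname{osc}\sigma_l=O(\eta2^{(l-n)/4})\quad(l\leq n),\qquad \operatorname{osc}S_n=O(\eta).
\end{equation}

\smallskip\noindent{\it Step 2: the choice of the $c_{j,m}$.}
Consider each unassigned pair $(j,m)$ for which $(m+\frac14)T_j\leq\sigma_n(\xi_n)$. Let $k=k_{j,m}$ be the least index with $\sigma_k(\xi_n)\geq mT_j$, and let $Y_{j,m}$ be the value of $y_j(k)$ at $\xi_n$. We take for $c_{j,m}$ a number of least modulus such that
$$|Y_{j,m}+c_{j,m}|=\varrho_{j,m+1}.$$
By (iii), $||Y_{j,m}|-\varrho_{j,m}|\leq R_j/4$, and so $|c_{j,m}|\leq\frac34R_j$.

Since each step increases $\sigma$ by at most $2\mu$, we have $n-k\geq T_j$. The H\"older continuity of $\zeta_j$, together with (\ref{osc}) and $\beta_j^{-1}\leq T^5j^{2M+2j+N}$, then gives
\begin{equation}\label{measure}
|y_j(k_{j,m})-Y_{j,m}|\leq C2^{-T_j/4}\bigl(\beta_j^{-1}+T^2j^N\bigr)\leq1\qquad\text{on }\Xi_n,
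\end{equation}
for all $j$, if $T$ is large. The pairs which remain unassigned affect $D$ only for $\sigma>\sigma_n(\xi_n)+T/4$. Thus later assignments do not change $S_0,\dots,S_{n+1}$ on $\Xi_n$.

\smallskip\noindent{\it Step 3: the choice of $\Xi_{n+1}$.}
Lemma \ref{stretchlemma} gives three subintervals of $\Xi_n$ on which $|u_1^n|^2\in\cI_{\omega_n}$. By (\ref{osc}), the values of $P_n$ on them are within $O(\eta)$ of three unit vectors at mutual angles $2\pi/3$. Hence on one of them, which we call $\Xi_{n+1}$,
$$\re\bigl(P_n\overline{S_n(\xi_n)}\bigr)\leq-\bigl(\tfrac12-O(\eta)\bigr)|S_n(\xi_n)| .$$
We have $S_{n+1}=S_n+P_n-d_n$ with $|d_n|\leq\frac1{50}$, and $|P_n-d_n|\leq1.1$. At points where $|S_n|\leq10$ it follows that $|S_{n+1}|\leq12$. At the other points, (\ref{osc}) gives $\re((P_n-d_n)\bar S_n)\leq-0.4|S_n|$, and so $|S_{n+1}|\leq|S_n|$. This proves (i) and (ii) for $n+1$.

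\smallskip\noindent{\it Step 4: the higher modes.}
Fix $\xi\in\Xi_{n+1}$ and $j\geq2$. If $\sigma_{n+1}\leq T_j/2$, lemma \ref{windowlemma} with $n_1=0$ gives $|y_j(n+1)|\leq3\mu+R_j/10\leq R_j/4$.

Otherwise $(m+\frac12)T_j<\sigma_{n+1}\leq(m+\frac32)T_j$ for some $m\geq0$. Then $c_{j,m}$ has been assigned, and $|\sigma_{k_{j,m}}-mT_j|\leq1$. Lemma \ref{windowlemma} with $n_1=k_{j,m}$ and (\ref{measure}) give
$$\bigl||y_j(n+1)|-|Y_{j,m}+\kappa c_{j,m}|\bigr|\leq R_j/10+1\leq R_j/4,$$
where $0\leq\kappa\leq1$, and $\kappa=1$ if $\sigma_{n+1}\geq(m+\frac34)T_j$. This proves (iii) and (\ref{track}) for $n+1$.

Finally, (\ref{track}) implies $|\zeta_j(u^{n+1})|\leq3000\,Tj^{N-1}\beta_j$. Since $u^{n+1}\in\cB_*$ and $|u_1^{n+1}|\leq1+\eta$, we conclude that $u^{n+1}\in\cG$. This completes the induction.
\end{proof}

\section{The Dirichlet to Neumann map}\label{dnsec}
We now apply theorem \ref{steerth} with the zero profile, which keeps all higher modes small.

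\begin{theorem}\label{chaosth}
Let $\lambda=\pm1$, $L>0$, $r\in\N$, and $\delta>0$. There exist $\tau>0$, a $\tau$-periodic function $g\in C^\infty(\R)$ which vanishes near $t=0$ and satisfies $\|g\|_{C^r}<\delta$, an interval $\mathcal A\subset(\frac12,2)$, and numbers $0<c_-<c_+$, such that problem (\ref{nls}) with $g_0=Ag$ has the following properties.
\begin{itemize}
\item[$(a)$] For every sequence $\omega_2,\omega_3,\ldots\in\{0,1\}$ there is an amplitude $A(\omega)\in\mathcal A$ such that the solution with $q_0=0$ is global, has bounded derivatives of all orders, and satisfies
\begin{equation}\label{read}
|g_1(n\tau)|\leq c_-\ \text{ if }\ \omega_n=0,\qquad |g_1(n\tau)|\geq c_+\ \text{ if }\ \omega_n=1 .
\end{equation}
\item[$(b)$] For every $A\in\mathcal A$, the map $q(\cdot,0)\mapsto q(\cdot,\tau)$ restricts to a homeomorphism of a compact set $\cK\subset C^\infty([0,L])$. The rule (\ref{read}), with $n\in\Z$, defines a continuous map of $\cK$ onto $\{0,1\}^\Z$ which intertwines this homeomorphism with the shift. In particular, its topological entropy is at least $\log2$.
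\end{itemize}
\end{theorem}
\begin{proof}
We use the smooth case with $N=3$. Let $\eps_0=\pi K_0/(3\tau)$, $g=\sqrt{\eps_0}\,G$, and $A=\sqrt{K/K_0}$, and let $\mathcal A$ be the range of $A$. Then $\|g\|_{C^r}\to0$ as $\tau\to\infty$. For $u^n\in\cG$ we have
$$|g_1(n\tau)|^2=\eps|u^n_x(0)|^2=\frac{2\eps_0}{\pi}\bigl(|u_1^n|^2+O(\eta^2)\bigr).$$
Hence $|u_1^n|^2\in\cI_{\omega_n}$ implies (\ref{read}) with $c_\pm^2=\frac{2\eps_0}\pi(1\pm\frac\eta4)$. By lemmas \ref{lawlemma} and \ref{avlemma}$(a)$, an orbit in $\cG$ yields a solution with bounded derivatives of all orders.

$(a)$ Let $u^0=0$. Two applications of (\ref{law}) show that $u^1\in\cG$ and $|\zeta_j(u^2)|\leq3\beta_j$. By lemma \ref{avlemma}$(b)$, we have $u^1_1=1+o(1)$ and $\partial_Ku^1=o(1)$. A second application of that lemma gives
$$u_1^2=e^{i\alpha}+1+o(1),\qquad \partial_Ku^2=i\alpha'e^{i\alpha}e_1+o(1),\qquad \alpha=-\lambda K-\phi_*K/K_0 ,$$
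where the superscript denotes the second iterate. By (\ref{K0}), as $K$ varies, $\alpha$ sweeps a window centered at $2\pi/3$ modulo $2\pi$, of half-width $2\eta+O(\eta^3)$. As in the proof of lemma \ref{stretchlemma}, the function $K\mapsto|u_1^2|^2$ covers $[1-\eta,1+\eta]$ and has derivative of modulus $\sqrt3+O(\eta)$, whereas $\|\partial_Ku^2\|=1+O(\eta)$. Thus an arc of $K\mapsto(u^2,K)$ is an admissible curve in $\cG$. Theorem \ref{steerth} with $\varrho=0$ provides the required $K$.

$(b)$ Fix $K$. Let $\cK$ consist of the points which have a two-sided orbit in $\cG$ with $|u_1^n|^2\in\cI_0\cup\cI_1$ for all $n$. On $\cG$ the $L^2$ and $C^\infty$ topologies agree, and $F$ is continuous and injective. Hence $\cK$ is compact, $F$ is a homeomorphism of $\cK$, and the itinerary is continuous.

By lemma \ref{lawlemma}, theorem \ref{steerth} applies to the curve $u=\sqrt Ie^{i\pi/3}e_1$. Given $\omega\in\{0,1\}^\Z$ and $k\in\N$, we take a point with forward itinerary $\omega_{-k},\omega_{-k+1},\dots$ and apply $F^k$ to it. Any limit point as $k\to\infty$ belongs to $\cK$ and has itinerary $\omega$.
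\end{proof}

\subsection{The perturbative scheme}
For $q_0=0$ and $g_0=Ag$, the scheme of \cite{LF3}, truncated at a given order, approximates $g_1(t)$ by a polynomial in $A$ of at most that degree. The next result applies to any such approximation.

\begin{corollary}\label{pertcor}
In theorem \ref{chaosth}$(a)$, let $n\geq2$. If a polynomial $Q(A)$ differs from $g_1(n\tau)$ by less than $(c_+-c_-)/2$ at all the amplitudes $A(\omega)$, then $\deg Q\geq2^{n-3}$.
\end{corollary}
\begin{proof}
By theorem \ref{steerth}, the $2^{n-2}$ words $\omega_2\cdots\omega_{n-1}$ correspond to intervals of amplitudes, and these are disjoint by (\ref{itin}). Each contains amplitudes $A(\omega)$ with $\omega_n=0$ and with $\omega_n=1$. Hence the real polynomial $|Q(A)|^2-(c_++c_-)^2/4$ changes sign in each of them.
\end{proof}

\subsection{Action-angle variables}
If $\lambda=1$ and $g_0=0$, solutions of (\ref{nls}) extend to odd periodic solutions. The Birkhoff coordinates of \cite{GK} then turn the flow into a rotation of each coordinate. No such description survives for the data of theorem \ref{chaosth}.

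\begin{corollary}\label{aacor}
There is no continuous injective map $Z:\cK\to\C^\N$ under which the period map takes the form $Z_j\mapsto e^{i\alpha_j}Z_j$, with real $\alpha_j$ depending only on $(|Z_k|)_{k\in\N}$.
\end{corollary}
\begin{proof}
The moduli $|Z_k|$ would define a factor on which the dynamics is the identity, and on each fiber the dynamics would be an isometry. The entropy is at most that of the factor plus the supremum of the entropies of the fibers \cite[Theorem 17]{Bow}. It would therefore vanish.
\end{proof}

\section{Growth of Sobolev norms}\label{growthsec}
With an increasing profile, theorem \ref{steerth} pumps ever higher modes.

\begin{theorem}\label{growthth}
Let $\lambda=\pm1$, $L>0$, $r_0\in\N$, and $\delta>0$. There exist $r\geq r_0$, $\tau>0$, and a $\tau$-periodic function $g_0\in C^r(\R)$ with $\|g_0\|_{C^r}<\delta$, such that the solution of (\ref{nls}) with $q_0=0$ belongs to $C([0,\infty);H^{2r-2})$ and satisfies
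$$\sup_{t\geq0}\|q(\cdot,t)\|_{H^{r_0}}<\delta,\qquad \|q(\cdot,n\tau)\|_{H^{2r-2}}\geq n^{1-\delta}\quad\text{for all large } n .$$
\end{theorem}
\begin{proof}
We use the finite case, with $N\geq5$, $6/(N+1)<\delta$, $M\geq r_0$, and $r=M+(N-1)/2$. We apply theorem \ref{steerth} to the curve from the proof of theorem \ref{chaosth}$(a)$, with any $\omega$ and with
$$\varrho_{j,m}=R_j\min\bigl(m/2,\ j^{N-5/2}\bigr).$$
Lemma \ref{avlemma}$(a)$ with $m=r-1$, applied period by period, gives the stated regularity. The same lemma with $m=M$ gives $\|q\|_{H^{2M}}\leq C\sqrt\eps$ for all $t$. Also $\|g_0\|_{C^r}\leq C\sqrt\eps$.

Let $u^n$ be the resulting orbit, which is the solution at time $(n+2)\tau$. If $n\geq6Tj^{N+1}/\mu$, then $\sigma_n\geq3j^{N-5/2}T_j$, and (\ref{track}) gives $|y_j(n)|\geq\frac12j^{N-5/2}R_j$. Thus $|\zeta_j(u^n)|\geq cj^{-2M-1}$, where $c$ denotes positive constants independent of $j$ and $n$. Since $2r-2=2M+N-3$, estimate (\ref{tame}) yields $\|u^n\|_{2r-2}\geq cj^{N-5}$. Choosing $j$ as large as possible, we obtain $\|u^n\|_{2r-2}\geq cn^{(N-5)/(N+1)}$. The exponent exceeds $1-\delta$.
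\end{proof}

\appendix

\section{The large $\tau$ limit}\label{avapp}
In this appendix we prove lemma \ref{avlemma}. For $|t|\leq3$ and $|t-\tau|\leq3$ the problem is the periodic NLS equation for odd functions, so we concentrate on $[0,\tau]$.

\subsection{A priori bounds}
The function $be^{it/4}$ solves the linear equation. Hence
$$v=u-a(t/\tau)be^{it/4}-\Gamma(t-\tau)(1-x/\pi)$$
vanishes at both ends and satisfies
$$iv_t+v_{xx}=\eps\cN(u)-i\tau^{-1}a'(t/\tau)be^{it/4}-i\Gamma'(t-\tau)(1-x/\pi).$$
Under (\ref{level}), the $t$-derivatives of order at most $m$ of the last two terms are bounded in $L^1(0,\tau;L^2)$, uniformly in $\tau$. Local existence and uniqueness with $\partial_t^lu\in C(H^{2m-2l})$ follow from the usual contraction argument for the time-differentiated equations (cf.\ \cite{K}). The compatibility conditions hold because $G$ vanishes near $t=0$.

Suppose for the moment that $|u|\leq C$. We bound $\|\partial_t^lu\|$, $l\leq m$, by induction on $l$. If the lower derivatives are bounded in $L^2$, the equation bounds those of order at most $l-2$ in $H^2$, and gives $\|\partial_t^{l-1}u\|_{H^2}\leq C_{m,B}(1+\|\partial_t^lu\|)$. In each term of $\partial_t^l\cN(u)$ we estimate a factor of highest order in $L^2$ and the other two in $L^\infty$. This yields
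$$\|\partial_t^l\cN(u)\|\leq C_{m,B}\bigl(1+\|\partial_t^lu\|\bigr).$$
Since $\eps\tau\leq C$, the $L^2$ estimate for $\partial_t^lv$ and Gronwall's inequality complete the induction. The identity $u_{xx}=\eps\cN(u)-iu_t$ then gives the bounds in $(a)$. Near $t=\tau$ it also shows inductively that the even $x$-derivatives of order less than $2m$ vanish at both ends. Thus $u(\cdot,\tau)\in X^{2m}$.

\subsection{Averaging}
For a sequence $z=(z_j)$ and $0\leq s\leq1$, let
$$U=\sum_jz_je^{-ij^2t}e_j+a(s)be^{it/4}.$$
The function $e^{ij^2t}\int\cN(U)e_j\,dx$ is $8\pi$-periodic in $t$, and we compute its mean. Terms containing $e^{\pm it/4}$ or $e^{it/2}$ do not contribute. A term $z_k\bar z_lz_m$ contributes only if $k^2-l^2+m^2=j^2$ and $j\pm k\pm l\pm m=0$, which forces $\{k,m\}=\{j,l\}$. Moreover,
$$\int_0^\pi e_j^2e_k^2\,dx=\frac{2+\delta_{jk}}{2\pi},\qquad \int_0^\pi b^2\cos2jx\,dx=\frac{\sinh\pi}{2(1+4j^2)} .$$
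The mean is therefore
$$\cN^0_j=\Bigl[\frac{4\lambda}\pi\bigl(\|z\|^2+a^2\|b\|^2\bigr)+\frac{\sinh\pi}{2\pi}a^2\nu_j-\frac\lambda\pi|z_j|^2\Bigr]z_j .$$
Let $z(s)$ solve $iz_j'=\eps\tau\cN_j^0$ with $z_j(0)=u_j(0)$, and set $s=t/\tau$ in $U$. The moduli $|z_j|$ are constant, so $z_j(1)=F^0(u)_j-\beta_j$.

Let $U_\Gamma$ solve the linear equation with zero initial data and boundary values $\Gamma(t-\tau)$ and $0$. It vanishes for $t<\tau-12$, is bounded in $H^{2M}$, and satisfies
$$\frac d{dt}\bigl(e^{ij^2t}(U_\Gamma)_j\bigr)=i\sqrt{2/\pi}\,j\,e^{ij^2t}\,\Gamma(t-\tau).$$
By the choice of $\chi$, we have $U_\Gamma(\cdot,\tau)=\sum\beta_je_j$.

The difference $w=u-U-U_\Gamma$ has zero initial and boundary values, and
$$iw_t+w_{xx}=\eps\bigl(\cN(u)-\cN(U)\bigr)+\eps e^{it\partial_x^2}Y(t,t/\tau).$$
Here $e^{it\partial_x^2}$ is the Dirichlet propagator, $Y(t,s)$ is $8\pi$-periodic in $t$ with mean zero, and $\|Y\|+\|\partial_sY\|\leq C$. Integration by parts gives $\|\int_0^tY(t',t'/\tau)dt'\|\leq C$. Also $\|\cN(u)-\cN(U)\|\leq C(\|w\|+\|U_\Gamma\|)$. Gronwall's inequality and interpolation with the $H^4$ bound give
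\begin{equation}\label{close}
\|w\|\leq C\eps,\qquad \|w\|_{H^2}\leq C\eps^{1/2}.
\end{equation}
For large $\tau$ this improves the provisional bound $|u|\leq\sup|U+U_\Gamma|+1$. By continuity, the solution therefore exists and obeys all the above estimates on $[0,\tau]$. In particular, $\|F-F^0\|\leq C\eps$.

The $L^2$ estimate for the difference of two bounded solutions shows that $u(\cdot,t)$ is Lipschitz in the initial point $(u,K)$, with constant $C$. Used backward in time, it shows that $F$ is injective.

Let a dot denote differentiation along a curve with $\|\dot u(\cdot,0)\|+|\dot K|\leq1$. By interpolation, $u$ depends continuously in $L^\infty$ on the point of the curve. Hence $\dot u$ exists in $L^2$, is continuous along the curve, and solves
$$i\dot u_t+\dot u_{xx}=\eps\cN'(u)\dot u+\eps(\dot K/K)\cN(u)$$
with zero boundary values. The function $\dot U$ satisfies the same equation with $U$ in place of $u$, up to an error $\eps e^{it\partial_x^2}Y_1(t,t/\tau)$. Here $Y_1$ has the properties of $Y$: its mean vanishes by differentiation, and the bounds hold because $U,\partial_sU$ are bounded in $L^\infty$ and $\dot z,\partial_s\dot z,\partial_s^2\dot z$ are bounded in $\ell^2$. By (\ref{close}), $\sup_x|u-U|\leq C\eps^{1/2}+\sup_x|U_\Gamma|$. Gronwall's inequality now gives $\|\dot u-\dot U\|\leq C\eps^{1/2}$, which completes the proof.

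\section{The large $j$ asymptotics}\label{highapp}
In this appendix we prove lemma \ref{highlemma}. The coordinate $\zeta_j$ will be the pairing of $u$ with an approximate solution of the equation linearized about a smoothed version of $u$. We say that we work at {\it level $m$} when (\ref{level}) holds. Constants may then depend on $m$ and $B$. Level $M$ is always available.

\subsection{Smoothing in time}
Fix $j\geq2$ and let $\Omega=j^\alpha$, where $\alpha>0$ is chosen below. Let $p$ be the convolution of $u$ in $t$ with $\Omega\phi_0(\Omega t)\phi_1(t)$. Here $\phi_0$ is a Schwartz function whose Fourier transform equals $1$ near $0$, and $\phi_1\in C_c^\infty(-1,1)$ equals $1$ near $0$. The moments of this kernel agree with those of the delta function up to $O(\Omega^{-\infty})$. Hence, at level $m$, lemma \ref{avlemma}$(a)$ and Taylor's formula give
\begin{equation}\label{moll}
\begin{aligned}
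\|\partial_t^lp\|_{H^{2i}}&\leq C_l\,\Omega^{(l+i-m)_+},&& i\leq m,\\
\|\partial_t^l(u-p)\|_{H^{2i}}&\leq C\Omega^{l+i-m},&& l+i\leq m .
\end{aligned}
\end{equation}

The construction in the next subsection involves only the derivatives $\partial_t^lp\in H^{2i}$ with $l+i\leq d$, where $d$ depends only on $N$. We write $Y=\cO(w)$ if, at each available level $m$,
$$\|\partial_t^lY\|\leq C_l\,w\,\Omega^{(l+d-m)_+},\qquad l\geq0 .$$
For $m\geq d$, bounds of this form are preserved by Leibniz' rule. We fix $\alpha$, and then $M\geq2d$, so that
\begin{equation}\label{alphaM}
\Omega^{d+N+3}=j^{1/8},\qquad \Omega^{d+2-M}\leq j^{-N-5}.
\end{equation}

\subsection{Approximate solutions}
Let $V=4\lambda\eps|p|^2$ and $W=2\lambda\eps p^2$. For functions $f,h$ of $(x,t)$ and $\theta$ of $t$, define the residuals
\begin{align*}
r_1&=f_{xx}+j^2f+(i\partial_t+\theta-V)f-Wh,\\
r_2&=h_{xx}-j^2h-(i\partial_t+\theta+V)h-\bar Wf .
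\end{align*}
We start from $\theta=\theta_0+\theta_2j^{-2}$ and
\begin{align*}
f&=(1+f_2j^{-2}+f_4j^{-4})\sin jx+(f_1j^{-1}+f_3j^{-3})\cos jx,\\
h&=(h_2j^{-2}+h_4j^{-4})\sin jx+(h_3j^{-3}+h_5j^{-5})\cos jx .
\end{align*}
Let $\mathcal L_\pm=\partial_x^2\pm(i\partial_t+\theta_0)-V$. The residuals are $\cO(\eps j^{-4})$ provided that
\begin{align*}
2f_{1x}&=\theta_0-V,& 2h_2&=-\bar W,\\
2f_{2x}&=-\mathcal L_+f_1,& 2h_3&=2h_{2x}-\bar Wf_1,\\
2f_{3x}&=\mathcal L_+f_2+\theta_2-Wh_2,& 2h_4&=-2h_{3x}+\mathcal L_-h_2-\bar Wf_2,\\
2f_{4x}&=-\mathcal L_+f_3-\theta_2f_1+Wh_3,& 2h_5&=2h_{4x}+\mathcal L_-h_3-\bar Wf_3 .
\end{align*}
We require $f_2,f_4$ to have mean zero in $x$, and $f_1,f_3$ to vanish at both ends. The latter conditions determine $\theta_0$ and $\theta_2$. Since $f_{2x}=V_x/4$ at both ends and $V_x(\pi,t)=0$, we find
\begin{equation}\label{thetas}
\theta_0=\frac{4\lambda\eps}\pi\|p\|^2,\qquad \theta_2=\frac{V_x(0,t)}{4\pi}+\cO(\eps^2).
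\end{equation}

Next we subtract from $h$ the boundary layer
$$\frac{h(0,t)\sinh j(\pi-x)+h(\pi,t)\sinh jx}{\sinh j\pi},$$
which is annihilated by $\partial_x^2-j^2$. Now $f$ and $h$ vanish at both ends. The residuals are $\cO(\eps j^{-7/2})$ in $L^2$ and $\cO(\eps j^{-4})$ in $L^1$.

We then add to $\theta,f,h$ the corrections
$$\tilde\theta=-\frac2\pi\int_0^\pi r_1\sin jx\,dx,\quad \tilde f=-(\partial_x^2+j^2)^{-1}(r_1+\tilde\theta\sin jx),\quad \tilde h=-(\partial_x^2-j^2)^{-1}r_2 .$$
The inverses are taken with Dirichlet conditions, the first on the orthogonal complement of $\sin jx$. Both have norm at most $1/j$. The new residuals are
\begin{gather*}
(i\partial_t+\theta+\tilde\theta-V)\tilde f-W\tilde h+\tilde\theta(f-\sin jx),\\
-(i\partial_t+\theta+\tilde\theta+V)\tilde h-\bar W\tilde f-\tilde\theta h,
\end{gather*}
so they gain a factor $1/j$. We perform this step $N+2$ times. In every step $\tilde\theta=\cO(\eps j^{-4})$, where the first step uses the $L^1$ bound, and $\tilde f,\tilde h$ are $\cO(\eps j^{-5/2})$ in $H^2$.

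Finally we make $\theta$ real. Let $\rho=\int(|f|^2-|h|^2)dx$. One integration by parts in $\int f_1\sin2jx\,dx$ shows that $\rho=\frac\pi2+\cO(\eps j^{-2})$. The definition of the residuals gives
$$\rho'+2\rho\im\theta=2\im\int(\bar fr_1+\bar hr_2)\,dx .$$
Hence replacing $(f,h,\theta)$ by $(\rho^{-1/2}f,\rho^{-1/2}h,\re\theta)$ does not change the order of the residuals. We have obtained a real $\theta$, and functions $f,h$ vanishing at both ends, with
\begin{equation}\label{quasi}
\begin{gathered}
f-e_j,\quad h,\quad f_x(0,t)-\sqrt{2/\pi}\,j,\quad h_x(0,t)\quad\text{all }\ \cO(\eps/j),\\
\theta=\theta_0+j^{-2}\re\theta_2+\cO(\eps j^{-4}),\qquad r_1,r_2=\cO(\eps j^{-N-11/2}).
\end{gathered}
\end{equation}

\subsection{The definitions and the proof of $(a)$}
Let $\theta_0[u]$ and $\theta_2[u]$ denote $\theta_0$ and $\re\theta_2$ computed from $u$ instead of $p$. They do not depend on $j$. By (\ref{moll}) and (\ref{alphaM}) at level $M$,
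\begin{equation}\label{thetau}
|\theta-\theta_0[u]-j^{-2}\theta_2[u]|\leq C\eps j^{-4}.
\end{equation}
Fix $\phi\in C_c^\infty(-1,1)$ with $\int\phi=1$. We define
\begin{gather*}
\Phi(t)=j^2t+\int_0^t\theta,\qquad \Pi(t)=\int_0^\pi(u\bar f-\bar u\bar h)\,dx,\qquad \zeta_j=\int\phi\,e^{i\Phi}\,\Pi\,dt,\\
\Theta=\int_0^\tau\theta_0[u]\,dt,\qquad \vartheta=-\lambda\int_0^\tau\theta_2[u]\,dt,\qquad P=\int\chi(t-\tau)e^{i\int_\tau^t\theta_0[u]}dt .
\end{gather*}
The number $\zeta_j$ involves the solution only for $|t|\leq2$, where $G=0$. It is therefore defined on all of $\cB_*$.

To evaluate $\Theta$ and $\vartheta$ we use (\ref{thetas}) and replace $u$ by $U$. By (\ref{close}) the error is at most $C\eps^{1/2}$. The cross terms between the two parts of $U$ have frequencies $k^2+\frac14$ and contribute at most $C\eps$. Since $b(0)b'(0)=-\frac14\sinh\pi$, the remaining terms equal $\Theta^0$ and $\vartheta^0$. Clearly $|P-1|\leq C\eps$.

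The solution is Lipschitz in $L^2$ with respect to the initial point and bounded in $H^{2M}$. By interpolation and the equation, the derivatives $\partial_t^lu\in H^{2i}$ with $l+i\leq M/2$ are H\"older continuous with exponent $\frac12$. All operations in the construction are bounded uniformly in $j$, and $\eps\tau\leq C$. This proves $(a)$.

\subsection{Proof of $(c)$}
Write (\ref{ueq}) as $iu_t+u_{xx}-Vu-W\bar u=E$. Then $E=E_1+E_2$, where
$$E_1=-2\eps\cN(p),\qquad E_2=\eps\bigl[\cN(u)-\cN(p)-\cN'(p)(u-p)\bigr].$$
Two integrations by parts in $x$ give
\begin{multline}\label{green}
i\frac d{dt}\bigl(e^{i\Phi}\Pi\bigr)=e^{i\Phi}\Bigl[-G\bar f_x(0,t)-\bar G\bar h_x(0,t)\\
+\int(E\bar f+\bar E\bar h)\,dx-\int(u\bar r_1+\bar u\bar r_2)\,dx\Bigr].
\end{multline}
Let $\kappa(t)=\int_{t-\tau}^t\phi$. This function is supported in $[-1,\tau+1]$, equals $1$ on $[1,\tau-1]$, and satisfies
$$e^{i\Phi(\tau)}\zeta_j(Fu)-\zeta_j(u)=\int\kappa\,\frac d{dt}\bigl(e^{i\Phi}\Pi\bigr)dt .$$
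We insert (\ref{green}) and write $e^{i\Phi}=e^{ij^2t}\varpi$, so that $|\varpi|=1$ and $\varpi'=\cO(\eps)$. Each term is estimated at level $m$ by integration by parts in $t$, using $\eps\tau\leq C$ and (\ref{alphaM}).

\begin{itemize}
\item In the terms with $r_1,r_2$ we integrate $m$ times. They contribute at most $Cj^{-2m-N-11/2}\Omega^d$.
\item Since $E_1=\cO(\eps)$, we may integrate $m+N+3$ times. The contribution is at most $Cj^{-2m-2N-6+1/8}$.
\item Each term of $E_2$ contains at least two factors $u-p$ or $\bar u-\bar p$. We estimate the most differentiated factor in $L^2$ and the others in $H^2$. Then (\ref{moll}) gives $\|\partial_t^lE_2\|\leq C\eps\Omega^{2-m}$ for $l\leq m$. After $m$ integrations the contribution is at most $Cj^{-2m}\Omega^{d+2-m}$.
\item The first term of (\ref{Gdef}) produces the frequencies $j^2\pm\frac14$, with amplitudes whose derivatives are $\cO(\eps j)$. After $m+N+3$ integrations the contribution is at most $Cj^{-2m-2N-5+1/8}$.
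\item The $k$th term of $\Gamma$ produces the frequencies $j^2\pm k^2$ on an interval of bounded length. A nonzero frequency contributes at most $C(\beta_k/k)j^{9/8}|j^2\pm k^2|^{-m-N-3}$. For $k\leq j/2$ the frequency is at least $j^2/2$. For $k>j/2$ it is at least $j$ in modulus, and $\sum_{k>j/2}\beta_k/k\leq Cj^{-2m-2}$.
\end{itemize}
Together these contributions are at most $C_{m,B}j^{-2m-N-5}$.

There remains the term $k=j$ of $\Gamma$ in $G\bar f_x(0,t)$. It contributes
$$e^{i\Phi(\tau)}\beta_j\int\chi(t-\tau)\,e^{i\int_\tau^t\theta}\;\frac{\bar f_x(0,t)}{\sqrt{2/\pi}\,j}\,dt .$$
By (\ref{quasi}) at level $M$ and (\ref{thetau}), the integral differs from $P$ by at most $C\eps j^{-2}$. Finally, $j^2\tau\in2\pi\Z$, and by (\ref{thetau}) the real number $\delta_j=\int_0^\tau\theta\,dt-\Theta-\vartheta\nu_j$ satisfies $|\delta_j|\leq Cj^{-4}$. This proves $(c)$.

\subsection{Proof of $(b)$}
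For $|t|\leq3$, $u$ is a bounded odd periodic solution. The standard product estimates give $\|\partial_t^lu(\cdot,t)\|_{s-2l}\leq C_s\|u(\cdot,0)\|_s$ for $2l\leq s$. Integrating by parts $m$ times in the definition of $\zeta_j$, and using (\ref{quasi}) at level $M$, we obtain (\ref{tame}).

To prove (\ref{smoothing}), we write $\Pi=u_j(t)+\tilde\Pi$ with $\tilde\Pi=\int(u(\bar f-e_j)-\bar u\bar h)dx$. By interpolation, $u$ is of H\"older class $C^{s/2}$ in $t$ with values in $L^2$. By (\ref{quasi}) at level $\lfloor s/2\rfloor$, the $C^{s/2}$ norm of $\phi\varpi\tilde\Pi$ is at most $C\eps j^{-1}\Omega^{d+1}$. Hence $\tilde\Pi$ contributes at most $C\eps j^{-s-7/8}$ to $\zeta_j$, which is consistent with (\ref{smoothing}).

For the term $u_j(t)$ we use a well-known smoothing argument (cf.\ \cite{ET}). The quantity $\theta_0[u]$ is constant for $|t|\leq3$ and differs from $\theta$ by at most $C\eps j^{-2}$. Let $\hat u_k$, $k\in\Z$, be the Fourier coefficients of $u$, and let $v_k=e^{i(k^2+\theta_0[u])t}\hat u_k$. It suffices to show that $v(t)-v(0)$ has norm at most $C\eps$ in $H^{s+1}$. We have
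$$i\frac{dv_k}{dt}=2\lambda\eps\Bigl(\sum_{\substack{k_1-k_2+k_3=k\\ k_1,k_3\neq k}}e^{2i(k-k_1)(k-k_3)t}v_{k_1}\bar v_{k_2}v_{k_3}-|v_k|^2v_k\Bigr).$$
The last term is bounded in $H^{s+1}$, and so is the part of the sum in which two of the $|k_i|$ are at least $|k|/10$. In the remaining terms the frequency $2(k-k_1)(k-k_3)$ has modulus at least $|k|$. Since $dv/dt$ is bounded in $H^s$, one integration by parts in $t$ gains the missing derivative. This completes the proof of lemma \ref{highlemma}.

\end{document}
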